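\documentclass[aps,prb,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\begin{document}

\title{Unitary scattering and complete localization in two-dimensional $d$-wave superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all quasiparticle states of a disordered two-dimensional $d$-wave superconductor are exponentially localized. The result holds for the Bogoliubov-de Gennes (BdG) equations on the infinite square lattice with a fixed pairing amplitude. It requires only a nonzero concentration of unitary scatterers and an arbitrarily small admixture of continuously distributed potentials. There is no restriction on the energy, the filling or the size of the gap. In particular, the model has no mobility edge and no band of extended impurity states.
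\end{abstract}

\maketitle

Potential scattering leaves the gap of an ordinary superconductor intact \cite{anderson}. A $d$-wave superconductor has no such protection. Its gap has nodes, and a strong nonmagnetic scatterer, such as Zn in a cuprate, creates a resonance near the Fermi level. At finite concentration these resonances form a band. Whether the quasiparticles in this band can cross a macroscopic sample decides whether the material conducts heat and spin at low temperature. Here we answer this question rigorously for a tight binding model.

Lee \cite{lee} argued from scaling theory that unitary scatterers localize the states below an energy $\gamma_0$. Balatsky and Salkola \cite{bs} argued that the long tails of the impurity states restore extended states at the lowest energies. Franz, Kallin and Berlinsky \cite{fkb} solved the BdG equations self-consistently on clusters of up to $50\times50$ sites. They found evidence for localization below $\gamma_0$ and apparently extended states above it. They needed an exaggerated gap, and left the weak coupling case open.

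Sigma model calculations later predicted that all states are localized \cite{sfbn,asz}. Numerical scaling supports this \cite{zst}, although Ref.~\cite{ahm} did not see the saturation of the participation ratio reported in Ref.~\cite{fkb}. To our knowledge, existing proofs for such matrix Hamiltonians in two dimensions need either an energy in or near a spectral gap \cite{gm,dds} or strong disorder \cite{ess}. They do not reach a nodal superconductor with dilute impurities.

A recent preprint by OpenAI \cite{oai} gives a proof of pure point spectrum for the scalar two-dimensional Anderson model with uniformly distributed potentials. We borrow its strategy, but do not use its theorem. The quadratic form (\ref{Q}) and its monotonicity come from there. So does the plan of Lemmas 4 and 5: adaptive linear data, a logarithmic profile, an analytic test function, and a bootstrap by resampling.

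In the scalar model the potential moves every level in the same direction. In a superconductor it moves electrons and holes in opposite directions. Averaging over it then neither mimics absorption nor gives the usual spectral averaging \cite{sw}. Moreover, in a dilute alloy most sites have no potential at all. Lemmas 1 and 2 and the final spectral argument overcome these obstacles.

We consider the BdG operator for $\psi=(u,v)^T$ on $\mathbb Z^2$,
\begin{align}
H\psi(x)&=(V_x-\mu)\tau_3\psi(x)+\hat t\psi(x),\label{H}\\
\hat t\psi(x)&=\sum_\delta(-t\tau_3+\Delta_\delta\tau_1)\psi(x+\delta).\nonumber
\end{align}
Here $\tau_i$ are Pauli matrices, $\delta$ runs over the nearest neighbor vectors, and $\Delta_{\pm\hat x}=-\Delta_{\pm\hat y}=\Delta_d$ is real. The $V_x$ are independent, with a common law $\nu$ on $\mathbb R\cup\{\infty\}$. A site with $V_x=\infty$ is a unitary scatterer, or vacancy. There $\psi=0$ and no equation is imposed. We assume
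\begin{equation}
\nu(\{\infty\})>0,\qquad \nu(dV)\ge\rho(V)\,dV,\label{nu}
\end{equation}
for some continuous $\rho>0$ on $\mathbb R$, however small.

\smallskip
\noindent{\bf Theorem.} {\it Let $t\Delta_d\neq0$, let $\mu$ be arbitrary, and assume (\ref{nu}). With probability one, $H$ has a complete orthonormal set of eigenfunctions, and each satisfies
\[
|u_n(x)|+|v_n(x)|\le C_ne^{-|x|/\xi_n}
\]
with finite $C_n$ and $\xi_n$.}
\smallskip

One example is a dilute set of unitary scatterers together with Gaussian white noise of arbitrarily small variance. Another has $V_x=0$ except on an arbitrarily small fraction of sites. Nearly all of these impurities are unitary, and the rest have a uniformly distributed phase shift.

We use units with $t^2+\Delta_d^2=1$ and measure distances in the maximum norm. Matrix norms are Hilbert-Schmidt unless stated otherwise, and $\av$ is the disorder average. Constants $C,c>0$ may depend on the model and the energy, but not on any length. A {\it solution in} $\Lambda$ is a function on $\Lambda$ and its neighbors that vanishes at the vacancies of $\Lambda$ and obeys $H\psi=E\psi$ at its other sites. The restriction of $H$ to $\Lambda$ is $H_\Lambda$.

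Let $\cE$ be a countable set containing $0$, the exceptions in Lemma 1, and every energy that is an eigenvalue with positive probability on some finite set or torus. Until the last step we fix $E\notin\cE$.

We begin with a single impurity complex: a straight dead-end chain of $m$ sites, walled in by vacancies. Site $1$ is the closed end and site $m$ is the {\it mouth}. Put $a_j=V_j-\mu$ and $T=-t\tau_3\pm\Delta_d\tau_1$, so that $T^2=1$. Eliminating the sites in turn replaces the on-site matrix of $H-E$ at the mouth by $h=h_m$, where
\begin{equation}
h_1=a_1\tau_3-E,\quad h_{j+1}=a_{j+1}\tau_3-E-Th_j^{-1}T.\label{rec}
\end{equation}
The matrix $Z=(h+i)(h-i)^{-1}$ is symmetric and unitary. Such matrices form a compact manifold, on which $h$ may have infinite eigenvalues, and each step of (\ref{rec}) is a diffeomorphism of it. The invariant measure on this manifold is the circular orthogonal ensemble (COE).

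\smallskip
\noindent{\bf Lemma 1.} {\it For all but countably many $E$ there are $m$ and $c>0$ such that the image of $\prod_j\rho(V_j)dV_j$ under $V\mapsto Z$ is at least $c$ times the COE.}
\smallskip

{\it Proof.} By compactness and the implicit function theorem, it suffices to reach every $Z$ at a point where the derivative has full rank.

We first reach $h_k=0$. This means that the isolated chain of $k$ sites has a doubly degenerate level at $E$. Let $\Psi_j$ be the $2\times2$ matrix solution with $\Psi_0=0$ and $\Psi_1=1$. First order perturbation theory gives
\begin{equation}
\Psi_k^T\,\delta h_k\,\Psi_k=\sum_jq_j\,\delta a_j,\qquad q_j=\Psi_j^T\tau_3\Psi_j.\label{q}
\end{equation}
Call a chain {\it regular at} $E$ if the $q_j$ span the real symmetric $2\times2$ matrices.

Take $k=2n+1$ and $a=(s,0,\dots,0,-s)$. The real operator $\psi_j\mapsto(-1)^ji\tau_2\psi_{k+1-j}$ commutes with the chain Hamiltonian and squares to $-1$. Since an eigenfunction is fixed by $\psi_1$, every level is exactly double. The levels are therefore analytic in $s$ and never cross. The spectrum is symmetric because $\tau_2H\tau_2=-H$, so the middle level is zero.

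The next level $E_n(s)$ equals $2\sin[\pi/(2n+2)]$ at $s=0$. As $s\to\infty$ it tends to $2\sin(\pi/2n)$ if $n\ge2$, and to $\infty$ if $n=1$. Thus the functions $\pm E_n(s)$ take all but countably many real values.

In an orthonormal basis of the eigenspace, $q_1-q_k$ is $E_n'(s)$ times the identity. At $s=0$ we have $\Psi_j=T^{j-1}\sin j\vartheta/\sin\vartheta$ with $0<\vartheta<\pi/2$. Then $q_1$ and $q_2$ are nonzero multiples of $\tau_3$ and $T\tau_3T$. These are traceless, and independent because $t\Delta_d\ne0$. By analyticity the chain is regular except at isolated $s$. So, for all but countably many $E$, a neighborhood of $h=0$ is reached with full rank.

Now run (\ref{rec}) backward from any target, $h\mapsto T(a\tau_3-E-h)^{-1}T$. For $a=0$ an infinite eigenvalue goes to $0$ and then to $-1/E$. Hence $h$ is finite after zero, one or two such steps. A finite $h$ stays finite for large $a$, and its image tends to $0$ as $a\to\infty$. Three backward steps thus bring any target into the above neighborhood, and $m=k+3$ works. $\Box$

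We now turn to a finite density of impurities. Divide the lattice into square cells of side $m+2$. The {\it core} of a cell is the cell without its four corner sites. Each core site on the edge of the cell can be the mouth of a chain running straight inward, with the rest of the core vacant.

By (\ref{nu}) and Lemma 1, the law of a core is a mixture. With a fixed positive probability the cell is a {\it port}. It then contains one such chain, with a uniformly chosen mouth, absolutely continuous potentials, and $Z$ distributed exactly as the COE. Otherwise the core follows the remaining part of its law. This is only a way of sampling $\nu$, and does not change the model.

The {\it environment} consists of all the data except the chain potentials in the ports. It is independent of the matrices $Z$. Lengths are now counted in cells, and $B_r$ denotes a translate of $[-r,r)^2$.

The ports are rare, so we must show that a wave cannot avoid them. Call a solution {\it silent} if it vanishes on the chains of all ports in its domain. Equivalently, $\psi=\hat t\psi=0$ at their mouths, with the other chain sites eliminated.

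\smallskip
\noindent{\bf Lemma 2.} {\it For every $k$, the probability that some silent solution in $B_r$ is nonzero on the central cell is at most $C_kr^{-k}$. This also holds if the ports were defined at a different energy.}
\smallskip

{\it Proof.} For a linear space of solutions, let $N_r$ be the dimension of its restriction to $B_r$. Let $n_r$ count the cells of $B_r$ on which it does not vanish identically. Since $E\notin\cE$, the values on any one of the $r$ rings of cells in $B_{2r}\setminus B_r$ determine a solution inside. Therefore
\begin{equation}
N_r\le Cn_{2r}/r.\label{dim}
\end{equation}

We also use a counting principle. Visit a list of cells in order, and impose a random linear condition in each. Suppose that whenever the current space violates a given linear condition in the cell, its dimension drops with probability at least $p$. Then the mean number of cells violated at the end is at most $1/p$ times the initial dimension. Indeed, each such cell was already violated when it was visited.

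Give each port an independent uniform label in $\{1,\dots,k\}$, and replace all chains by vacancies. Call $\hat t\psi$ on an emptied core its {\it defect}. A silent solution is a solution for this new configuration whose defect vanishes at each mouth. Fix a label $j$. We claim that, for every $l$,
\begin{quote}
$(*)$ with probability at least $1-C_lr^{-l}$, all solutions in $B_r$ with no defect on the cores labeled $j$ vanish on the central cell.
\end{quote}

To see this, refill those cores independently from the law of the other cores. The refilled configuration is independent of their positions, and (\ref{dim}) still holds almost surely. The solutions in $(*)$ remain solutions, and obey $\psi=\hat t\psi=0$ on a Bernoulli set of cores. Write this set as a union of $l+2$ independent Bernoulli sets, and impose them in successive rounds.

In one round, apply the counting principle to the cells of $B_{3r}$ and the restriction to $B_{4r}$. On average the new space is nonzero on at most $CN_{4r}$ of these cores. A solution vanishing on four cores around a common vertex also vanishes on the enclosed corner sites, because $E\notin\cE$. So (\ref{dim}) gives
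\[
\av N_r^{\rm new}\le Cr^{-1}\av N_{4r}^{\rm old}.
\]
Start from $N\le Cr^2$ and shrink the box by a factor $4$ in each round. This proves $(*)$.

Now impose the mouth conditions, one label at a time. The mouth is uniformly distributed, so the counting principle applies again. After round $j$, on average at most $CN_{4r}$ cores labeled $j$ in $B_{3r}$ carry a defect. Use $(*)$ with radius $r^{1/4}$ around each cell of $B_{2r}$. Wherever $(*)$ holds, a cell counted by $n_{2r}$ must lie within $r^{1/4}$ of such a core. Hence
\[
\av N_r^{\rm new}\le Cr^{-1/2}\av N_{4r}^{\rm old}+Cr^{1-l/4}.
\]
For large $l$, the $k$ rounds give $\av N_r\le Cr^{2-k/2}$. Since $k$ is arbitrary, the lemma follows. $\Box$

Group the cells into $\ell\times\ell$ blocks, and eliminate the chain sites other than the mouths. Call a block {\it good} if
\begin{equation}
\|\psi\|^2_{\rm block}\le K\sum_{\rm mouths}\left(|\psi|^2+|\hat t\psi|^2\right)\label{good}
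\end{equation}
for every $\psi$ that solves the equation, except possibly at the mouths, in the surrounding $3\times3$ blocks. The sum runs over that region, and the left side includes the sites adjacent to the block.

A finite $K$ exists whenever all silent solutions give zero on the left. By Lemma 2 we can fix $\ell$, and then $K$, so that a block is bad with probability at most $\epsilon$, for any prescribed $\epsilon$. Any $n$ given blocks are then all bad with probability at most $\epsilon^{n/9}$. We take $\epsilon$ small enough for the usual Peierls estimates.

Next we introduce scattering amplitudes, working on a torus. To {\it open} the ports in a set $U$ of cells, replace their matrices $h$ by $-i$. This turns $H-E$ into a complex symmetric matrix $\cL$ with imaginary part $-YY^T$, where $Y$ embeds the two components at each open mouth. A null vector of $\cL$ would vanish at these mouths and give an eigenfunction of $H$. Thus $G=\cL^{-1}$ exists almost surely, and
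\[
S^U=1+2iY^TGY
\]
is symmetric and unitary. With $\hat S=S^{U\cup J}$, the resolvent identity shows that closing the ports in $J$ gives $S^U=S(1)$, where
\begin{equation}
S(z)=\hat S_{UU}+z\hat S_{UJ}Z_J(1-z\hat S_{JJ}Z_J)^{-1}\hat S_{JU}.\label{close}
\end{equation}
This function is analytic and contractive in the unit disk, and unitary on the circle. The law of $Z_J$ is invariant under a common phase, so we may always insert an average $\langle\cdot\rangle_z$ over $|z|=1$. We need three consequences.

First, subharmonicity gives, for $A,D\subset U$,
\begin{equation}
\av\|S^{U\cup J}_{DA}\|^{1/2}\le\av\|S^U_{DA}\|^{1/2}.\label{sub}
\end{equation}

Second, for any contraction $P$ \cite{aenss,oai},
\begin{equation}
\big\langle\|X(1-zP)^{-1}X'\|^{1/2}\big\rangle_z\le C_0\|X\|^{1/2}\|X'\|^{1/2},\label{weak}
\end{equation}
with an absolute constant $C_0$. Indeed, $F=a^\dagger(1-zP)^{-1}a$ has positive real part, so $\langle|F|^{1/2}\rangle_z\le\sqrt2\,|a|$. Polarization gives (\ref{weak}) for vectors. Contracting $X$ and $X'$ with independent Gaussian vectors gives the general case.

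Third, for real functions $f,g$ on the cells, define
\begin{align}
\Q_U(f,g)&=\tfrac12\sum_{a,b\in U}\|S^U_{ab}\|^2(f_a-f_b)(g_a-g_b)\nonumber\\
&=\tr\big[gf-g(S^U)^\dagger fS^U\big],\label{Q}
\end{align}
and $\Q_U(f)=\Q_U(f,f)$. Then
\begin{equation}
\av\Q_U(f)\le\av\Q_{U\cup J}(f),\label{mono}
\end{equation}
even if $f$ depends on $S^{U\cup J}$.

To prove this, sample each COE matrix as $O\,{\rm diag}(z_1,z_2)O^T$, with $O$ Haar unitary and $z_1,z_2$ uniform phases. Absorbing $O$ into $S$ preserves symmetry and $\Q$, so we may close one channel at a time. Shift $f$ to vanish on that channel. Let $b$ be its diagonal entry, $w$ the rest of its column, and $S_0$ the remaining block. If $|b|=1$, then $w=0$ and nothing changes. Otherwise closing gives $S_0+\gamma ww^T$ with $\gamma=z/(1-zb)$, and $\Q$ changes by
\[
-2\,{\rm Re}\big(\gamma\,w^TfS_0^\dagger fw\big)-|\gamma|^2(w^\dagger fw)^2.
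\]
Since $\langle\gamma\rangle_z=0$, the mean change is not positive \cite{oai}. Time reversal symmetry is essential here.

\smallskip
\noindent{\bf Lemma 3.} {\it Let $W=B_r\setminus B_{r-w}$. There is an event, called ``$W$ is opaque,'' that depends only on the environment in $W$, has probability at least $1-Cre^{-cw}$, and implies the following. Let two systems have all ports of $W$ open, and agree on $W$ and on one side of it. Let $A$ be a set of open ports on that side, and $F$ the open ports of the first system on the other side. For large $w$ their scattering matrices obey}
\begin{equation}
\|S_{FA}\|\le e^{-cw}\|S'_{WA}\|,\quad\|S_{W\cup F,A}\|\le2\|S'_{WA}\|.\label{opaque}
\end{equation}

{\it Proof.} Count only those good blocks whose $3\times3$ neighborhoods lie strictly inside $W$. Let $d$ be the least number of such blocks on a path from the hole of $W$ to a given block, with diagonal steps allowed. By the Peierls estimate, $d\ge cw$ beyond $W$ with the stated probability. This is the event.

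Every bond leaving $\Omega_j=\{d\le j\}$ ends in a good block with $d=j+1$, and $j\le d\le j+2$ on its neighborhood. Let $\psi'$ be a wave in the second system, fed from $A$. Suppose that $A$ lies inside, and let $P_j$ be the sum of $|\psi'|^2$ over the open mouths outside $\Omega_j$. Current conservation equates $P_j$ to the flux out of $\Omega_j$. At an unfed open mouth $\hat t\psi'=i\psi'$, so (\ref{good}) gives
\[
P_{j+2}\le P_j\le C(P_{j-1}-P_{j+2}),\quad P_0\le C\|Y_W^T\psi'\|^2.
\]
Thus $P_j$ decays geometrically. Let $\partial$ consist of the endpoints of the bonds leaving $\Omega_j$ at the middle value of $j$. Using (\ref{good}) again,
\begin{equation}
\|\psi'\|_\partial\le Ce^{-cw}\|Y_W^T\psi'\|.\label{cut}
\end{equation}
If $A$ lies outside, use the sum inside $\Omega_j$ instead.

Let $\chi$ be the indicator of the source side of this cut, and $\psi$ the wave in the first system with the same source. Then
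\[
\psi-\chi\psi'=-G[\hat t,\chi]\psi'.
\]
Apply (\ref{good}) to the vectors $GYa$, and use that $Y^TGY$ is a contraction. This bounds the operator norm of $1_\partial GY$, and of its transpose $Y^TG1_\partial$, by $C$. Therefore $\|Y^T(\psi-\chi\psi')\|\le Ce^{-cw}\|Y_W^T\psi'\|$, which gives (\ref{opaque}). $\Box$

With all ports open, Lemma 3 gives $\av\|S_{ab}\|^2\le Ce^{-c|a-b|}$. Together with (\ref{mono}), this yields an Ohmic bound for every $U$ and every nonrandom $f$:
\begin{equation}
\av\Q_U(f)\le C\sum_{\langle ab\rangle}(f_a-f_b)^2.\label{ohm}
\end{equation}

This bound would still allow a conductance of order one at all scales. To exclude that, put
\[
\Gamma(A,D)=\av\|S^{A\cup D}_{DA}\|^{1/2}.
\]

\noindent{\bf Lemma 4.} {\it For every $\delta>0$ there are arbitrarily large $L$ such that $\Gamma(B_L,B_{9L}\setminus B_{3L})<\delta$ on some torus of side greater than $18L$.}
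\smallskip

{\it Proof.} We choose large integers $R$, $N$, $p$ and $L_0$, in this order. Put $L_k=p^kL_0$, and take a torus of side $n=100R^2L_N$. Below, $o(1)$ refers to $L_0\to\infty$. Suppose that $\Gamma\ge\delta$ for all of $L_1,\dots,L_N$. Let $f_a=(|a_1|,|a_2|)$, with coordinates in $[-n/2,n/2)$. Quadratic expressions are summed over the two components.

Take $L=L_k$ and a square $B_{2R^2L}$ in the positive quadrant. Define the concentric sets
\begin{gather*}
A'=B_L\setminus B_{L-L/p},\qquad W'=B_{3L+L/p}\setminus B_{3L},\\
I=A'\cup W',\qquad J=B_{2RL}\setminus B_{RL}.
\end{gather*}
Let $U$ be any nonrandom set that meets the square exactly in $I$. Let $\phi$ be the position relative to the center on $I$, and zero elsewhere. On $U$ it agrees with a Lipschitz function supported in $B_{8L}$, so $\av\Q_U(\phi)\le CL^2$. We claim that
\begin{equation}
\av|\Q_U(f,\phi)|\ge c_1L^2,\label{fluct}
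\end{equation}
with $c_1>0$ independent of $N$, $p$ and $L_0$.

Open $J$ as well, and write
\[
S_0=\hat S_{UU},\quad\beta=\|\hat S_{JU}\|^2,\quad\eta=\|\hat S_{W'A'}\|.
\]
Use (\ref{ohm}) with a function that equals $1$ on $J$ and falls logarithmically to $0$ on both sides. This gives $\av\beta\le C/\ln R$, and it is here that two dimensions are crucial. A linear cutoff between $A'$ and $W'$ gives $\av\eta^2\le C$.

We also have $\av\eta^{1/2}\ge\delta/2$. To see this, start with only $A=B_L$ and $W=B_{9L}\setminus B_{3L}$ open. If $W$ is opaque, opening $U\cup J$ as well reduces $\|S_{WA}\|$ by at most a factor $2$. If $A'$ and $W'$ are opaque, restricting to the block $W'A'$ costs $o(1)$. Failures of opacity contribute $o(1)$ to the mean. Finally, close the ports outside $U\cup J$ and use (\ref{sub}).

By H\"older's inequality, the event $\beta>1/2$ contributes at most $C(\ln R)^{-3/4}$ to $\av\eta^{1/2}$. So for large $R$,
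\begin{equation}
\av[\eta^2;\beta\le1/2]\ge(\delta/4)^4.\label{eta}
\end{equation}

Now close $J$ according to (\ref{close}), and consider
\[
\Phi(z)=\det S(z)\,\tr\big[\phi f-\phi S(z)^{-1}fS(z)\big].
\]
This is a polynomial in the entries of $S(z)$, so it is bounded and analytic in the disk. On the circle $|\Phi|=|\Q_U(f,\phi)|$. The mean value theorem therefore gives $\av|\Q_U(f,\phi)|\ge\av|\Phi(0)|$.

Suppose that $\beta\le1/2$ and that $J$ is opaque. The positive matrix $1-S_0^\dagger S_0$ has trace $\beta$. Hence $|\det S_0|\ge2^{-1/2}$, and $S_0^{-1}-S_0^\dagger$ has trace norm at most $2\beta$. Shift $f$ by a constant so that $f=\phi$ on $I$. Opacity gives $fS_0\phi=\phi S_0\phi$ up to an exponentially small error, because $n/L_0$ is fixed. The trace in $\Phi(0)$ is thus
\[
\tr\big[\phi^2-\phi S_0^\dagger\phi S_0\big]+O(\beta L^2)+o(1).
\]
Since $S_0$ is a symmetric contraction, the first term is at least
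\[
\tfrac12\sum_{a,b\in I}\|(S_0)_{ab}\|^2|\phi_a-\phi_b|^2\ge L^2\eta^2.
\]
With (\ref{eta}) and $R$ large, this proves (\ref{fluct}).

We now use (\ref{fluct}) at all $N$ scales. Start from $U_{N+1}=\emptyset$. Given $U_{k+1}$, fill the positive quadrant with a grid of disjoint squares $B_{2R^2L_k}$. In each square that misses $U_{k+1}$, add the set $I$. This defines $U_k$. The sets $I$ are thin, so the excluded squares cover an area of at most $CNR^2n^2/p$. For large $p$, at least $cn^2/(R^4L_k^2)$ squares are used.

Number these squares by $\alpha$, and put
\[
\tilde f=f-\lambda\sum_\alpha\phi_\alpha\,{\rm sgn}\,\Q_{U_k}(f,\phi_\alpha).
\]
The $\phi_\alpha$ have disjoint supports, so $\Q(\sum\pm\phi_\alpha)\le2\sum\Q(\phi_\alpha)$. Also $\tilde f=f$ on $U_{k+1}$. By (\ref{mono}) and (\ref{fluct}),
\begin{align*}
\av\Q_{U_{k+1}}(f)&\le\av\Q_{U_k}(\tilde f)\\
&\le\av\Q_{U_k}(f)-\sum_\alpha(2\lambda c_1-C\lambda^2)L_k^2.
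\end{align*}
For $\lambda=c_1/C$, each step lowers $\av\Q$ by at least $c_2n^2$, with $c_2>0$ independent of $N$. But (\ref{ohm}) gives $0\le\av\Q\le Cn^2$. This is a contradiction for $N>C/c_2$. $\Box$

\smallskip
\noindent{\bf Lemma 5.} {\it There is an $L$ such that, for all odd multiples $r$ of $L$ and all large tori of side divisible by $2L$,}
\begin{equation}
\Gamma(B_r,B_{9r}\setminus B_{3r})\le Cr^2e^{-r/L}.\label{exp}
\end{equation}

{\it Proof.} Take a large $L$ from Lemma 4, with $\delta$ to be fixed below. Tile the torus by squares $B_L$, and let $D=B_{9r}\setminus B_{3r}$. Consider a tile $A$ at distance $d_A>0$ from $D$. Unitarity always gives $\|S_{DA}\|^{1/2}\le2\sqrt L$.

For $d_A>28L$, surround $A$ by those annuli $W_k=B_{3^{k+1}L}\setminus B_{3^kL}$ that stop short of $D$. Let $k\ge2$ be the first index for which $W_k$ is opaque. The probability that there is none is at most $e^{-cd_A}$. Otherwise open $J=W_1\cup W_k$. By (\ref{close}) and (\ref{weak}),
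\[
\langle\|S_{DA}\|^{1/2}\rangle_z\le\|\hat S_{DA}\|^{1/2}+C_0\|\hat S_{DJ}\|^{1/2}\|\hat S_{JA}\|^{1/2}.
\]

We compare with two other systems. The system $S'$ lives on the torus of Lemma 4. It has the same $B_{9L}$, fresh disorder elsewhere, and $A\cup W_1$ open. The system $S''$ has fresh disorder in the hole of $W_k$, the original disorder elsewhere, and $W_k\cup D$ open. By Lemma 3, the right side above is at most $X\|S''_{DW_k}\|^{1/2}$, where
\[
X=e^{-cL}+2C_0\|S'_{W_1A}\|^{1/2}+C\sqrt L\,1_{\{W_1\ \text{not opaque}\}}.
\]
For large $L$ we have $\av X\le3C_0\delta$.

The variable $X$, the matrix $S''$, and the event that none of $W_2,\dots,W_{k-1}$ is opaque are independent. That event has probability $p_k$, with $p_2=1$ and $p_k\le e^{-c3^kL}$ for $k\ge3$. Split $W_k$ into its $8\cdot9^k$ tiles and use (\ref{sub}). This gives
\[
\Gamma(A,D)\le3C_0\delta\sum_kp_k\!\!\sum_{\tilde A\subset W_k}\!\!\Gamma(\tilde A,D)+2\sqrt Le^{-cd_A}.
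\]
Here $d_{\tilde A}\ge d_A-3^{k+1}L$. For large $L$, the sum $\sum_k8\cdot9^kp_k\exp(3^{k+1})$ is below an absolute constant $C_1$. Fix $\delta=1/(6C_0C_1)$. The finite quantity $\Gamma^*=\max_Ae^{d_A/L}\Gamma(A,D)$ then obeys $\Gamma^*\le\Gamma^*/2+C\sqrt L$. Summing over the tiles of $B_r$, again with (\ref{sub}), proves (\ref{exp}). $\Box$

We can now show that wavefunctions are insensitive to boundary conditions. Return to the infinite lattice, with $|x|$ in lattice units. Call $E$ {\it tame} if there is a $\kappa>0$ such that, for all but finitely many $x$, every solution in the square of radius $|x|/2$ about $x$ obeys
\begin{equation}
|\psi(x)|\le e^{-\kappa|x|}\max|\psi|.\label{tame}
\end{equation}
At a tame energy, every polynomially bounded solution decays exponentially. The Borel set $\cN$ of energies that are not tame is unchanged if finitely many potentials are altered. We claim that it almost surely has Lebesgue measure zero.

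Fix $E\notin\cE$. Take a box $B_{9r}$ centered at the cell of $x$ and lying inside the above square, with $r$ of order $|x|$. Embed it in a torus, and open $A=B_r$ and $D=B_{9r}\setminus B_{3r}$. Suppose that $D$ is opaque, and let $\chi$ be the indicator of the inside of its middle cut. A solution of the original equation, normalized to $\max|\psi|=1$, satisfies
\[
\cL\chi\psi=[\hat t,\chi]\psi-Y(h+i)Y^T\chi\psi.
\]
Applying $2iY_A^TG$ gives
\begin{multline*}
(S_{AA}Z_A-1)(h_A-i)Y_A^T\psi\\
=2iY_A^TG[\hat t,\chi]\psi-S_{AD}(h_D+i)Y_D^T\chi\psi.
\end{multline*}

The first term on the right is exponentially small by (\ref{cut}), and $S_{AD}$ is controlled by (\ref{exp}). The remaining factors have half moments that are polynomial in $r$. For $\|(1-S_{AA}Z_A)^{-1}\|$ this follows from (\ref{weak}). For $\|h_D+i\|$ it holds because the eigenvalue density of $h$ is Lorentzian.

By Markov's inequality, $\|(h_A-i)Y_A^T\psi\|\le e^{-cr}$ for all such $\psi$, except with probability $Ce^{-cr}$. At a closed mouth $|(h-i)\psi|^2=|\psi|^2+|\hat t\psi|^2$. So (\ref{good}) makes $\psi$ exponentially small on every good block well inside $A$.

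Let $\Lambda$ be the block of $x$ together with the bad blocks connected to it. By the Peierls estimate it has at most $|x|^{1/2}$ sites, except with a probability summable in $x$. The Borel-Cantelli lemma shows that, almost surely, all these estimates hold for all large $x$. Since $\Lambda$ is bordered by good blocks, (\ref{tame}) follows provided that
\begin{equation}
{\rm dist}(E,{\rm spec}\,H_\Lambda)\ge e^{-|x|^{2/3}}.\label{nonres}
\end{equation}

There are at most $C^{\sqrt{|x|}}$ connected sets of this size that contain $x$. In any configuration, the energies violating (\ref{nonres}) for one of them therefore have a measure summable in $x$. So almost every $E$ satisfies (\ref{nonres}) for all large $x$. Fubini's theorem proves the claim.

\smallskip
{\it Proof of the Theorem.} Let $P(dE)$ be the spectral resolution of $H$, and write
\begin{gather*}
\sigma(dE)=\sum_x(1+|x|)^{-3}\tr P(dE)(x,x),\\
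P(dE)(x,y)=\cM_E(x,y)\,\sigma(dE).
\end{gather*}
For $\sigma$-almost every $E$, the kernel $\cM_E$ is real, nonzero and positive semidefinite, and its columns are polynomially bounded solutions.

It suffices to show that these columns decay exponentially. Then $\sigma$ is carried by the eigenvalues. At each eigenvalue the columns span the eigenspace, and Gram-Schmidt orthogonalization gives the required basis. For $E\notin\cN$ the decay is already proved. The null set $\cN$ could still carry spectral weight, so we treat $\cN\setminus\cE$ and $\cE$ in turn.

Fix the ports defined at one reference energy. Regularity of a chain means that some minor of the $q_j$ is nonzero. These minors are polynomials in $E$ and the potentials, and by the proof of Lemma 1 they are not all trivial. We add to $\cE$ the finitely many energies at which they all vanish identically. At each $E\notin\cE$, all chains are then almost surely regular.

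We use the Birman-Solomyak formula \cite{bsol}. If $H_v=H_0+v\Pi$, with $\Pi$ self-adjoint and of finite rank, then
\[
\int_{v_1}^{v_2}\tr[\Pi P_v(\mathcal B)]\,dv=\int_{\mathcal B}\zeta(E)\,dE
\]
for Borel sets $\mathcal B$. Here $\zeta$ is the integrable spectral shift function of the pair $H_{v_2},H_{v_1}$. No sign condition on $\Pi$ is needed.

Take $v=V_x$ at a chain site, so that $\Pi$ is $\tau_3$ at $x$. Let $\mathcal B$ be the intersection of $\cN$ with a rational interval. This is a null set that does not depend on $v$. Since $v_1,v_2$ are arbitrary, the integrand vanishes for almost every $v$. The chain potentials are absolutely continuous. So, almost surely, $\tr[\tau_3\cM_E(x,x)]=0$ at all chain sites for $\sigma$-almost every $E\in\cN$.

Along a chain $\cM_E(j,j)=\Psi_j\cM_E(1,1)\Psi_j^T$. The last identity therefore reads
\[
\tr[q_j\cM_E(1,1)]=0,\qquad j=1,\dots,m.
\]
If the chain is regular, this forces $\cM_E(1,1)=0$. By positivity, all columns of $\cM_E$ then vanish on the chain.

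For a cell $b$, let $\mathcal P_b(E)$ be the following statement about the box of radius $|b|/2$ around $b$: all its chains are regular at $E$, and all its silent solutions vanish on $b$. For fixed $E\notin\cE$, Lemma 2 and the Borel-Cantelli lemma give $\mathcal P_b(E)$ for all large $b$, almost surely. We need this for all $E\notin\cE$ simultaneously.

The statement $\mathcal P_b(E)$ concerns ranks of matrices that are polynomial in $E$. Its truth value is therefore constant outside a finite set $\mathcal F_b$ of energies, determined by the box. By Fubini's theorem, this value is ``true'' for all large $b$. That settles all $E$ outside $\bigcup_b\mathcal F_b$. For $E\in\mathcal F_b\setminus\cE$, condition on the box of $b$. This fixes $E$ and leaves all distant boxes unaffected, so the fixed energy statement applies. There are only countably many such cases.

Thus, for $\sigma$-almost every $E\in\cN\setminus\cE$, the columns of $\cM_E$ are silent in all distant boxes. Hence they have finite support.

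Finally, fix $E\in\cE$. We use a standard dimension count \cite{lv}. Let $P'$ project on the eigenfunctions at $E$ that are orthogonal to all finitely supported ones. Suppose that such a $\psi$ vanishes at both ends of every bond leaving a square $\Lambda$. Then $1_\Lambda\psi$ is a finitely supported solution, so it is orthogonal to $\psi$ and must vanish. Hence
\[
\tr(1_\Lambda P')\le{\rm rank}(1_\Lambda P')\le C|\partial\Lambda|.
\]
By translation invariance, the mean of the left side is proportional to $|\Lambda|$. So $P'=0$ almost surely, and the eigenspace at $E$ has an orthonormal basis of finitely supported functions. We use this basis in place of the columns. Since $\cE$ is countable, the proof is complete. $\Box$
\smallskip

The theorem bears directly on the two pictures compared in Ref.~\cite{fkb}. Under (\ref{nu}), the extended impurity band of Ref.~\cite{bs} is absent for every $\Delta_d$, including the weak coupling regime that finite clusters could not reach. The states above $\gamma_0$ are localized as well. In this model $\gamma_0$ can therefore mark only a crossover in the localization length.

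The result has limits. The pairing amplitude is fixed, whereas Ref.~\cite{fkb} relaxed it self-consistently. A strictly two-valued potential is not covered, although an arbitrarily small change in its law brings it under (\ref{nu}). The chains used in the proof are extremely rare, so the argument gives no realistic estimate of $\xi_n$ and no bound uniform in energy.

In summary, we have proved exponential localization of the entire quasiparticle spectrum of a two-dimensional $d$-wave superconductor with arbitrarily dilute nonmagnetic disorder obeying (\ref{nu}). For this model, the proof establishes Lee's prediction and its extension to all energies in Refs.~\cite{sfbn,asz}, with impurity scattering treated exactly on the infinite lattice.

\end{document}
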